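\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\slope}{\mathrm{sl}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wh}{\widehat}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem*{maintheo}{Theorem}
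\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\title[Unitary principal series of split groups]
{Admissible unitary completions of principal series of split groups over $\Qp$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\geq 5$ and let $G$ be a split reductive group over $\Qp$ whose Weyl group contains $-1$, for instance a symplectic group, an odd orthogonal group or $E_8$. We prove that every locally analytic principal series of $G(\Qp)$ of dominant slope has a nonzero continuous equivariant map to an admissible unitary Banach representation. The weight is arbitrary and the slope may be arbitrarily large. The proof carries the $p$-adic Langlands correspondence for $\GL_2(\Qp)$ over to $G$, through Hilbert eigenvarieties and a chain of endoscopic transfers.
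\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Introduction}

Let $G$ be a split connected reductive group over $\Qp$, let $\chi$ be a continuous $p$-adic character of a split maximal torus, and let $I(\chi)$ be the corresponding locally analytic principal series. A $p$-adic Langlands correspondence for $G$ should attach to a trianguline parameter an admissible unitary Banach representation receiving a nonzero map from such an $I(\chi)$. One must therefore know for which $\chi$ such a map exists. There is a necessary condition, due to Emerton \cite[\S4.4]{Em}: the slope of $\chi$, that is, its valuation, has to be a nonnegative combination of positive roots. If the slope is zero, continuous induction gives the answer. In all other cases $I(\chi)$ has no visible invariant seminorm.

For $\GL_2(\Qp)$ the condition is sufficient. Berger and Breuil \cite{BB} proved that the completions attached to crystabelline representations are nonzero, irreducible and admissible, Colmez \cite{Co1} treated the other trianguline representations, and Pa\v{s}k\=unas \cite{Pa1} settled the case of a non-semisimple Frobenius. These proofs rest on a model of the completion in terms of $(\varphi,\Gamma)$-modules which is special to $\GL_2(\Qp)$.

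For other groups, most of the work concerns the locally algebraic vectors of $I(\chi)$, for which the existence of invariant norms was conjectured by Schneider--Teitelbaum \cite{ST2} and Breuil--Schneider \cite{BS}. There are results for discrete series \cite{So}, for small weights \cite{Vi,AKS,GK}, and for those parameters of $\GL_n$ which lie on an automorphic component of a local deformation ring \cite{CEG}. Eigenvarieties provide families of characters $\chi$ for which the answer is positive. The difficulty is to reach a \emph{given} $\chi$; for $\GL_n$ this is tied to modularity conjectures \cite{BHS}. Our main result is the following (\S\ref{final}).

\begin{maintheo}
Suppose that $p\geq 5$ and that the Weyl group of $G^{\rm der}$ contains $-1$. If the slope of $\chi$ is dominant and lies in the span of the roots, then there is a nonzero continuous $G(\Qp)$-equivariant map from $I(\chi)$ to an admissible unitary Banach representation of $G(\Qp)$.
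\end{maintheo}

The hypothesis on $G$ means that its simple factors have type $A_1$, $B_n$, $C_n$, $D_{2n}$, $E_7$, $E_8$, $F_4$ or $G_2$. Nothing is assumed about the weight of $\chi$, its ramification, or the size of its slope. We prove the theorem for all slopes in a union of cones, each containing the dominant chamber (Theorem \ref{main}). It follows that $I(\chi)$ has an invariant norm when its weight is generic (Corollary \ref{generic}). We also obtain cases of the Breuil--Schneider conjecture in every weight, regular or not (Corollary \ref{bs}).

The proof is global. The dual group $\wh G$ contains a subgroup $\wh H_0$ of maximal rank $n$ and of type $A_1^n$, and $\chi$ determines $n$ trianguline representations of dimension $2$. We first realize these \emph{exactly} as local components of points of Hilbert eigenvarieties over one totally real field. For this we use Ramakrishna's method \cite{Ra,Ta}, with extra places above $p$ to provide the missing dimensions; compare \cite{FKP}, where local components are prescribed modulo a power of $p$. The case of $\GL_2(\Qp)$ enters through the local-global compatibility theorem of Pan \cite{Pan}. We then transfer the classical points to a form of $G$ which is compact at infinity. The group $H_0$ is in general not endoscopic for $G$, so the transfer takes several steps, and at each step we must show that the form obtained survives in the stable trace formula. This comes from a positivity argument using the supercuspidal packets of \cite{DR,Ka1}. Finally we interpolate the transfer, following the idea of Chenevier \cite{Ch}. No Galois representation attached to automorphic forms on $G$ is needed, which is why exceptional groups are covered.

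The theorem falls short of the full converse to Emerton's condition. It does not reach the nonnegative slopes outside our cones, the types $A_n$ ($n\geq 2$), $D_{2n+1}$ and $E_6$, or base fields other than $\Qp$. We also do not prove that the completions obtained are irreducible.

\subsection{Notation}

Throughout, $p\geq 5$. We normalize $\val$ and $|\cdot|$ by $\val(p)=1$ and $|p|=p^{-1}$. We fix an isomorphism $\overline{\Q}_p\simeq\C$ and use it without mention. The letter $L$ denotes a finite extension of $\Qp$, enlarged whenever necessary, with ring of integers $\OO$ and residue field $k$. Uniformizers correspond to geometric Frobenius elements, so that the cyclotomic character is $\eps(x)=x|x|$. The absolute Galois group of a field $F$ is written $\Gal_F$. Admissibility of Banach representations is meant in the sense of \cite{ST1}. A unitary representation $\Pi$ with unit ball $\Pi^0$ is admissible if and only if the smooth representation $\Pi^0/p$ is.

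We fix a split maximal torus $T$ of $G$, opposite Borel subgroups $B=TN$ and $\overline B$, and a Chevalley model. We write $X=X^*(T)$, $W$ for the Weyl group, and $\eta_G$ for half the sum of the positive roots. The \emph{slope} of a continuous character $\chi:T(\Qp)\to L^\times$ is the element $\slope(\chi)\in X\otimes\R$ such that $\langle\slope(\chi),y\rangle=\val\,\chi(y(p))$ for all $y\in X_*(T)$.

Over any $v$-adic field, an element $t$ of $T$ is \emph{contracting} if $|\alpha(t)|_v<1$ for every positive root $\alpha$. If $\pi$ is a smooth representation of finite length, $J(\pi)$ is its normalized Jacquet module with respect to $B$. The characters of $T$ occurring in $J(\pi)$ are the \emph{exponents} of $\pi$.

If $E$ is a number field, $\A$ is its ring of ad\`eles, and $\Sigma_\infty$, $\Sigma_p$, $\Sigma_\ell$ are its sets of places above $\infty$, $p$, $\ell$.

\section{Principal series and eigenvarieties}

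\subsection{Locally analytic principal series}

We record here a self-similarity property of principal series. We use it to pass from a product of groups to one of its factors.

Let $I(\chi)$ be the space of locally analytic functions $f:G(\Qp)\to L$ such that $f(\bar bg)=\chi(\bar b)f(g)$ for $\bar b\in\overline B(\Qp)$, with the action by right translation. Put $N_0=N(\Zp)$. The functions supported on $\overline B(\Qp)N_0$ are identified with the locally analytic functions on $N_0$. Among them is the Banach space $A$ of rigid analytic functions on $N_0$. It has an orthonormal basis of monomials, which are eigenvectors for conjugation by $T$.

If $tN_0t^{-1}\subset N_0$ and $f$ is a locally analytic function on $N_0$, then
\begin{equation}\label{selfsim}
f=\chi(t)^{-1}\sum_{u\in tN_0t^{-1}\backslash N_0}u^{-1}t\cdot f_u,
\qquad\text{where } f_u(x)=f(txt^{-1}u)\text{ for }x\in N_0 .
\end{equation}
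If $f\in A$, then $f_u\in A$ and $\|f_u\|\leq\|f\|$. For any $f$, the $f_u$ lie in $A$ once $t$ is a large power of a contracting element. Hence $A$ generates $I(\chi)$.

If $|\chi(t)|>1$, then \eqref{selfsim} shows that every continuous equivariant map from $I(\chi)$ to a unitary representation vanishes on $A$, and so is zero. This is Emerton's necessary condition.

\begin{lemm}\label{oneplace}
Let $G'$ be a second split group and $\chi'$ a character of its torus. If $I(\chi\otimes\chi')$ has a nonzero continuous equivariant map to an admissible unitary Banach representation $\Pi$ of $(G\times G')(\Qp)$, then $I(\chi)$ has one to an admissible unitary Banach representation of $G(\Qp)$.
\end{lemm}

\begin{proof}
Let $A'\subset I(\chi')$ be as above. It is stable under a small compact open subgroup $K'$ of $G'(\Qp)$, which acts continuously on it. Fix a contracting element $t$ for $G'$. Let $\Pi_1$ be the space of continuous $K'$-equivariant maps $F:A'\to\Pi$ such that
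\[ F(f)=\chi'(t)^{-1}\sum_u u^{-1}t\cdot F(f_u)\qquad\text{for all } f\in A'. \]
It is a Banach space for the operator norm, and $G(\Qp)$ acts on it by isometries. The given map $\Phi$ induces a continuous equivariant map $I(\chi)\to\Pi_1$, namely $h\mapsto(f\mapsto\Phi(h\otimes f))$. This map is nonzero because $A\,\wh\otimes\,A'$ generates $I(\chi\otimes\chi')$.

Since $t$ is contracting, there are finitely many monomials $f^{(1)},\dots,f^{(d)}$ such that $f_u\in\sum_j\OO f^{(j)}+p\chi'(t)A'^0$ for all $u$ and all $f$ in the unit ball $A'^0$. Therefore
\[ \|F\|\leq|\chi'(t)|^{-1}\max_j\|F(f^{(j)})\|\qquad\text{for } F\in\Pi_1 . \]
So $\Pi_1$ is isomorphic to a closed $G(\Qp)$-stable subspace of $\Pi^d$, and the action on it is continuous.

Choose $a$ with $|p^a|\leq|p\chi'(t)|$, and an open subgroup $K''\subset K'$ which fixes each $f^{(j)}$ modulo $p^aA'^0$. Evaluation at the $f^{(j)}$ gives a map $\Pi_1^0\to((\Pi^0/p^a)^{K''})^d$ whose kernel lies in $p\Pi_1^0$. The target is an admissible smooth representation of $G(\Qp)$. Hence so is its subquotient $\Pi_1^0/p$.
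\end{proof}

\subsection{$p$-adic automorphic forms}\label{padicforms}

This paragraph collects the known facts about eigenvarieties that we use.

Let $E$ be a totally real field in which $p$ splits completely. The isomorphism $\overline{\Q}_p\simeq\C$ identifies $\Sigma_\infty$ with $\Sigma_p$. Let $\GG$ be one of the following groups over $E$, assumed split at the places above $p$:
\begin{itemize}
\item a semisimple group which is compact at infinity;
\item the multiplicative group $D^\times$ of a totally definite quaternion algebra. In this case we fix a totally even Hecke character $\psi$ of finite order, and all representations and characters have central character $\psi$.
\end{itemize}
For a compact open subgroup $U^p$ of $\GG(\A_f^p)$, let $\cB(U^p)$ be the space of continuous functions $\GG(E)\backslash\GG(\A_f)/U^p\to L$. It is an admissible unitary Banach representation of $G_p=\GG(E\otimes\Qp)$. Let $\cT$ be the rigid space of characters of the split torus of $G_p$.

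\begin{defi}
We write $\cS(U^p)$ for the set of $\chi\in\cT(\overline{\Q}_p)$ for which there is a nonzero continuous $G_p$-equivariant map $I(\chi)\to\cB(U^p)$, after enlarging $L$. If $\GG=D^\times$ and $\fm$ is a maximal ideal of the Hecke algebra, we define $\cS(U^p)_\fm$ in the same way from the direct summand $\cB(U^p)_\fm$.
\end{defi}

Let $\pi$ be an automorphic representation with $U^p$-fixed vectors, such that $\pi_\infty$ is dual to the algebraic representation of highest weight $\xi=(\xi_v)_v$. If $\theta$ is an exponent of $\pi_p$, we call $\theta\,\xi\,|\eta_G|^{-1}\in\cT$ the \emph{classical point} attached to $(\pi,\theta)$.

For $D^\times$ we write points of $\cT$ as pairs $\mu=(\mu_1,\mu_2)$. The weight of $\mu$ is the restriction of $\mu_1$ to $(\Zp^\times)^{\Sigma_p}$. It is a point of the weight space $\cW$, which contains $\Z^{\Sigma_p}$. A classical point of weight $a\in\Z_{\geq0}^{\Sigma_p}$ has $\xi_v=(a_v,-a_v)$, and
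\begin{equation}\label{classicalgl2}
\mu_{1,v}(x)=\theta_{1,v}(x)\,x^{a_v}|x|^{-1/2}.
\end{equation}

\begin{prop}\label{eigen}
\begin{itemize}
\item[(i)] The sets $\cS(U^p)$ and $\cS(U^p)_\fm$ are closed analytic subsets of $\cT$, and $\cS(U^p)$ contains the classical points.
\item[(ii)] Each irreducible component of $\cS(U^p)_\fm$ has the dimension of $\cW$. It contains an affinoid open subset which is finite and surjective over a polydisc of $\cW$ centred at a point of $\Z^{\Sigma_p}$.
\item[(iii)] On such an affinoid, every point of weight $a\in\Z^{\Sigma_p}$ with all $a_v$ large enough is classical, and comes from a $\pi$ which contributes to $\cB(U^p)_\fm$.
\end{itemize}
\end{prop}

\begin{proof}
By \cite[Proposition 2.4]{KSc}, $I(\chi)$ is the quotient of the compact induction of an analytic principal series of the Iwahori subgroup by the relations $U_t=\chi(t)$. So a map $I(\chi)\to\cB(U^p)$ is the same thing as an overconvergent automorphic form with values in distributions, on which the operators $U_t$ act through $\chi$. Thus $\cS(U^p)$ is the image of the eigenvariety under its finite map to $\cT$, and similarly for $\cS(U^p)_\fm$. The assertions are then the standard properties of eigenvarieties for groups compact modulo the centre at infinity; see \cite{Bu,Lo,Han}. For (iii) one uses the control theorem and the fact that slopes are bounded on an affinoid.
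\end{proof}

\section{Transfer from a subgroup of type $A_1^n$}\label{transfer}

In this part $G$ is semisimple of rank $n$, and $-1\in W$. We transfer cusp forms of regular weight from a group of type $A_1^n$ to a compact form of $G$, keeping track of their exponents.

\subsection{Frames}

We begin by joining the two groups by a chain of endoscopic groups.

\begin{defi}
A \emph{frame} is a family $\beta_1,\dots,\beta_n$ of pairwise orthogonal positive roots such that $\beta_i^\vee\pm\beta_j^\vee$ is never a coroot. Its \emph{cone} is
\[ \sum_i\R_{\geq0}\beta_i=\{x\in X\otimes\R : \langle x,\beta_i^\vee\rangle\geq0\text{ for all } i\}. \]
\end{defi}

The cone of any frame contains the dominant chamber. Frames exist, by Kostant's cascade construction. Indeed, take for $\beta_1^\vee$ the highest coroot of a simple factor. The element $-s_{\beta_1}$ fixes $\beta_1$, so it is a product of reflections in roots orthogonal to $\beta_1$. These roots therefore form a system of rank $n-1$ whose Weyl group contains $-1$, and one continues by induction.

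Fix a frame. Let $\wh H_0\subset\wh G$ be the connected subgroup containing $\wh T$ whose roots are the $\pm\beta_i^\vee$. It is the image of a map $\SL_2^n\to\wh G$. Let $n_0$ be the image of the element with all components equal to $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. It acts on $\wh T$ by inversion.

\begin{lemm}\label{chain}
\begin{itemize}
\item[(i)] The group $X_*(T)/\sum_i\Z\beta_i^\vee$ is killed by $2$.
\item[(ii)] There are subgroups $\wh H_0\subsetneq\dots\subsetneq\wh H_m=\wh G$ and elements $s_j\in\wh T[2]$ such that $\wh H_{j-1}$ is the connected centralizer of $s_j$ in $\wh H_j$.
\item[(iii)] The element $\kappa=\eta_G-\frac12\sum_i\beta_i$ lies in $X$.
\end{itemize}
\end{lemm}

\begin{proof}
The centre of $\wh H_0$ commutes with $n_0$, so it lies in $\wh T[2]$. Its character group is the group in (i), which proves (i).

The set $\{\pm\beta_i^\vee\}$ is closed and symmetric, so it contains every coroot in the lattice it generates. Hence $\wh H_0$ is the connected centralizer of its centre. If $s_1,\dots,s_m$ generate this centre, let $\wh H_j$ be the connected centralizer of $s_{j+1},\dots,s_m$. After removing repetitions we get (ii).

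All elements of $n_0\wh T$ have the same square, and $n_0^2=(\sum_i\beta_i)(-1)$. This coset contains the Weyl element of a principal $\SL_2$, whose square is $(2\eta_G)(-1)$. Thus $(2\kappa)(-1)=1$ in $\wh T$, which means that $\kappa\in X$.
\end{proof}

We let $H_j$ be the split semisimple group with maximal torus $T$ which is dual to $\wh H_j$. Its positive roots are those which are positive for $G$.

\subsection{Parameters and test functions}\label{testfunctions}

We now set up the trace formula. The test functions are chosen so that its spectral side is a finite sum of characters of $T$.

Let $E$ be a totally real field, and let $\ell\neq p$ be a prime which splits completely in $E$. We assume that $\ell$ is large enough, in terms of $G$, for the results of \cite{DR,Ka1} to hold for all the $H_j$ over $\Q_\ell$. Let $H$ be one of the $H_j$.

\begin{defi}
A \emph{good parameter} for $H$ is a family $\phi=(\phi_v)_{v\in\Sigma_\infty\cup\Sigma_\ell}$ of Langlands parameters with values in $\wh H$, such that, up to conjugation:
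\begin{itemize}
\item[(i)] for $v\in\Sigma_\infty$, the parameter $\phi_v$ is discrete, it maps $\C^\times$ to $\wh T$, and its infinitesimal character $\lambda_v$ satisfies $|\langle\lambda_v,\alpha^\vee\rangle|\geq2$ for every root $\alpha$ of $G$;
\item[(ii)] for $v\in\Sigma_\ell$, the parameter $\phi_v$ is tame, the centralizer in $\wh G$ of the image of inertia is $\wh T$, and Frobenius maps to $n_0\wh T$.
\end{itemize}
\end{defi}

In both cases the centralizer of $\phi_v$ is $\wh T[2]$. A good parameter for $H_{j-1}$ is also one for $H_j$. For $v\in\Sigma_\ell$, DeBacker and Reeder \cite{DR} attach to $\phi_v$ a packet of depth zero supercuspidal representations of $H(E_v)$. Its members $\pi$ correspond to the characters $\langle\cdot,\pi\rangle$ of $\wh T[2]/Z(\wh H)$.

A \emph{form} of $H$ will mean an inner twist $H'$ over $E$ which is trivial at all finite places, together with an identification $H'(\A_f)=H(\A_f)$ coming from a trivialization. Changing the trivialization lets us use any hyperspecial subgroup at finitely many places. ``Unramified'' refers to $H(\OO_{E_v})$.

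Let $S\supset\Sigma_p$ be a finite set of finite places, disjoint from $\Sigma_\ell$. We say that $S$ is \emph{large} if no nontrivial extension of $E$ of degree at most $|W|$, unramified at all finite places, is completely split at all places of $S$. There are only finitely many extensions to exclude, so every $S$ is contained in a large one. Fix a large $S$ and a smooth character $\theta$ of $T(E_S)$.

\begin{defi}
The pair $(\phi,\theta)$ \emph{occurs} in $H'$ if there is a cuspidal automorphic representation $\pi$ of $H'(\A)$ such that $\pi_v$ lies in the packet of $\phi_v$ for $v\in\Sigma_\infty\cup\Sigma_\ell$, the character $\theta$ is an exponent of $\pi_S$, and $\pi$ is unramified at all other places.
\end{defi}

Fix a $W^S$-stable compact open subgroup $T_1\subset T(E_S)$ on which $\theta$ is trivial. Orbital integrals and characters are normalized by the square root of the Weyl discriminant, and the factor $\Delta_{\rm IV}$ is omitted from the transfer factors of \cite{LS}. Take a discrete series $\sigma$ of $H'(E\otimes\R)$ with parameter $\phi_\infty$, an element $s\in\wh T[2]$, and an element $t\in T(E_S)$ which is contracting for $H$ at each place of $S$. We define $f=\otimes_v f_v$ on $H'(\A)$ as follows.
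\begin{itemize}
\item At $v\in\Sigma_\infty$, $f_v$ is a pseudo-coefficient of $\sigma_v$ \cite{CD}.
\item At $v\in\Sigma_\ell$, $f_v=f_{\phi_v,s}=\sum_\pi\langle s,\pi\rangle f_\pi$. The sum is over the packet of $\phi_v$, and $f_\pi$ is a matrix coefficient of the contragredient of $\pi$ with $\tr\,\pi(f_\pi)=1$.
\item At $S$, $f_S=f_t$ is supported on the conjugates of $tT_1$, and its orbital integral on $tT_1$ is the constant $\mathrm{vol}(T_1)^{-1}$. Such a function exists because the elements of $tT_1$ are strongly regular and pairwise nonconjugate.
\item At the other places, $f_v$ is the unit of the spherical Hecke algebra.
\end{itemize}

\begin{lemm}\label{traceformula}
We have
\begin{equation}\label{tf}
\sum_\pi m(\pi)\Big(\prod_{v\in\Sigma_\ell}\langle s,\pi_v\rangle\Big)\tr\big(t\mid J(\pi_S)^{T_1}\big)=\sum_\fe\iota(\fe)\,ST^\fe(f^\fe).
\end{equation}
On the left, $\pi$ runs over the cuspidal representations with $\pi_\infty=\sigma$ which lie in the packet of $\phi_v$ at $v\in\Sigma_\ell$ and are unramified at the finite places outside $S\cup\Sigma_\ell$. Only finitely many of them satisfy $J(\pi_S)^{T_1}\neq0$. On the right, $\fe$ runs over the elliptic endoscopic data of $H'$, the constants $\iota(\fe)$ are positive, $f^\fe$ is a transfer of $f$, and $ST^\fe$ is the strongly regular elliptic part of the stable trace formula.
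\end{lemm}

\begin{proof}
The function $f$ is cuspidal at the places of $\Sigma_\infty\cup\Sigma_\ell$, supercuspidal at those of $\Sigma_\ell$, and supported on strongly regular elements at $S$. By the simple trace formula \cite[Theorem 7.1]{Ar}, its trace on the cuspidal spectrum is the sum of the strongly regular elliptic terms. The stabilization of that sum is the right side of \eqref{tf} \cite[Theorem 6.4.C]{KSh}, since transfer and the fundamental lemma are known \cite{Hal,Ng,Wa,Sh2}.

It remains to compute the traces. A unitary representation on which the pseudo-coefficient of $\sigma_v$ has nonzero trace has infinitesimal character $\lambda_v$. By \cite{SR} and the regularity of $\lambda_v$, it is a discrete series, hence equal to $\sigma_v$. The Weyl integration formula and Casselman's theorem \cite{Cas} give $\tr\,\pi_S(f_t)=\tr(t\mid J(\pi_S)^{T_1})$. Finally, the $\pi_S$ with $J(\pi_S)^{T_1}\neq0$ lie in finitely many Bernstein components. So the relevant $\pi$ have bounded level, and they are finite in number.
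\end{proof}

Distinct characters of $T(E_S)$ are linearly independent as functions of a contracting $t$. We may therefore speak of the coefficient of $\theta$ in \eqref{tf}.

\subsection{Transfer at $\ell$ and at infinity}

We compute here the transfers of the functions just defined. Either $H=H_j$, $H^\flat=H_{j-1}$ and $s=s_j$, or else $H^\flat=H$ and $s=1$. We write $\fe_s$ for the split endoscopic datum given by $s$ and the inclusion $\wh H^\flat\subset\wh H$. We assume that $\phi$ is a good parameter for $H^\flat$.

\begin{lemm}\label{atell}
Let $v\in\Sigma_\ell$. The transfer of $f_{\phi_v,s}$ to an endoscopic datum over $E_v$ which is not isomorphic to $\fe_s$ is zero. Its transfer to $\fe_s$ is a nonzero multiple of the function $\sum_{\phi'}f_{\phi',1}$ on $H^\flat(E_v)$, where $\phi'$ runs over the orbit of $\phi_v$ under the automorphisms of $\fe_s$.
\end{lemm}

\begin{proof}
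The regular orbital integrals of $f_\pi$ vanish outside the elliptic set. On that set they are given by the complex conjugate of the character $\Theta_\pi$. Let $S\Theta$ be the sum of the characters of the packet of $\phi_v$ on $H^\flat$; it is stable \cite{DR}. The main theorem of \cite{Ka1} says that
\[ \sum_\pi\langle s,\pi\rangle\Theta_\pi(\gamma)=\sum_{\delta'}\Delta(\delta',\gamma)S\Theta(\delta'), \]
where $\delta'$ runs over stable classes in $H^\flat(E_v)$. So the transfer to a datum $\fe$ vanishes at nonelliptic elements, and its stable orbital integral at an elliptic $\delta$ is
\[ \sum_{\delta'}\overline{S\Theta(\delta')}\sum_\gamma\Delta_\fe(\delta,\gamma)\overline{\Delta(\delta',\gamma)} . \]
Here $\gamma$ runs over the conjugacy classes in one stable class. They form a torsor under the dual of the finite group $\wh T_\delta^{\,\Gal_{E_v}}/Z(\wh H)$, where $T_\delta$ is the centralizer of $\delta$. Each of the two transfer factors transforms by a character under this action. The inner sum vanishes unless the two characters agree, that is, unless $(\fe,\delta)$ is isomorphic to $(\fe_s,\delta')$. This proves the first assertion.

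Now let $\fe=\fe_s$. The $\delta'$ which contribute are the $a(\delta)$, for $a$ an outer automorphism of $\fe_s$. The ratio $\Delta(a(\delta),\gamma)/\Delta(\delta,\gamma)$ is constant, because relative transfer factors are canonical. It equals $1$, because $\Delta$ is constant on related pairs in the split torus. So the stable orbital integral is $[\wh T_\delta^{\,\Gal_{E_v}}:Z(\wh H)]\sum_a\overline{S\Theta(a(\delta))}$. That of the function $f_{\phi_v,1}$ on $H^\flat(E_v)$ is $[\wh T_\delta^{\,\Gal_{E_v}}:Z(\wh H^\flat)]\,\overline{S\Theta(\delta)}$. The quotient of the two indices does not depend on $\delta$, and the lemma follows.
\end{proof}

At a real place, the conjugacy classes in a stable class no longer form a torsor, and we have to use several real forms. Let $v\in\Sigma_\infty$. Let $P_v$ be the set of classes of parameters $\phi'$ for $H^\flat$ such that $g\phi'g^{-1}=\phi_v$ for some $g\in\wh H$. Put $s(\phi')=gsg^{-1}$; this is a well defined element of $\wh T[2]$. Let $f_{\phi'}$ be a pseudo-coefficient of a discrete series of $H^\flat(\R)$ with parameter $\phi'$.

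\begin{lemm}\label{atinfinity}
Let $\varrho$ be a character of $\wh T[2]/Z(\wh H)$. There are a class $z\in H^1(\R,H_{\rm sc})$ and a discrete series with parameter $\phi_v$ of the twist of $H$ by $z$, whose pseudo-coefficient transfers to a nonzero multiple of $\sum_{\phi'\in P_v}\varrho(s(\phi'))f_{\phi'}$.
\end{lemm}

\begin{proof}
We use Shelstad's results \cite{Sh2}, in the form given in \cite[\S5.6]{Ka2}. The discrete series $\pi$ with parameter $\phi_v$ of the pure inner forms of $H$ correspond to the characters $\langle\cdot,\pi\rangle$ of $\wh T[2]$. The restriction of this character to $Z(\wh H)$ is the Kottwitz invariant of the form. If it is trivial, the form comes from $H^1(\R,H_{\rm sc})$ \cite[Theorem 1.2]{Ko}.

Take $\pi$ with $\langle\cdot,\pi\rangle=\varrho$. By the character identities, the stable character of a tempered parameter $\phi'$ of $H^\flat$ takes the value $c\,\varrho(s(\phi'))$ on the transfer if $\phi'\in P_v$, and $0$ otherwise. Here $c\neq0$ does not depend on $\phi'$. These values determine the stable orbital integrals \cite{Sh1}.
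\end{proof}

\subsection{From $H_0$ to $G$}

We can now move along the chain, changing the real forms at each step.

Take $s=1$ and $H'=H$ in \eqref{tf}. By Lemma \ref{atell}, only the datum $\fe=H$ contributes. We write $M_H(\phi;t)=ST^H(f)$ for the common value of the two sides. It does not depend on $\sigma$, and it is a combination of characters of $t$ with \emph{nonnegative} coefficients.

\begin{prop}\label{inner}
Let $H'$ be any form of $H$. Then $(\phi,\theta)$ occurs in $H'$ if and only if $\theta$ has a positive coefficient in $M_H(\phi;t)$.
\end{prop}

\begin{proof}
Take $s=1$ and any $\sigma$. Again only $\fe=H$ contributes. By \cite{Sh1}, the transfer of $f$ is a nonzero multiple of the corresponding function on the split group, and the constant does not depend on $t$. So the left side of \eqref{tf} is a nonzero multiple of $M_H(\phi;t)$. There is no cancellation on that side when $s=1$.
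\end{proof}

\begin{prop}\label{step}
If $(\phi,\theta)$ occurs in a form of $H_{j-1}$, then it occurs in a form of $H_j$.
\end{prop}

\begin{proof}
Write $H^\flat=H_{j-1}$, $H=H_j$ and $s=s_j$. Let $\varrho=(\varrho_v)_{v\in\Sigma_\infty}$ be a family of characters of $\wh T[2]/Z(\wh H)$. Lemma \ref{atinfinity} provides classes $z_v$ and a discrete series $\sigma$. The map $H^1(E,H_{\rm sc})\to\prod_{v\in\Sigma_\infty}H^1(\R,H_{\rm sc})$ is onto, and $H^1(E_v,H_{\rm sc})$ is trivial for finite $v$. So the $z_v$ come from a form $H_\varrho$ of $H$. We apply \eqref{tf} to $H_\varrho$, $\sigma$ and $s$.

Suppose that a datum $\fe$ contributes. Its group is unramified at the finite places outside $S\cup\Sigma_\ell$ \cite[Proposition 7.5]{Ko}. It is split at $S$, because $f_t$ is supported on split tori. At $\Sigma_\ell$, the datum is isomorphic to $\fe_s$ by Lemma \ref{atell}. The splitting field of the group has degree at most $|W|$, and $S$ is large, so the group is split over $E$. Split data are classified by the same objects in $\wh H$ over $E$ and over $E_v$. Hence $\fe\simeq\fe_s$.

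The transfer of $f_t$ to $H^\flat$ is a nonzero multiple of $\sum_wf_{w(t)}$. Here $w$ runs over the elements of the Weyl group of $H(E_S)$ such that $w(t)$ is contracting for $H^\flat$. This set of $w$ contains $1$ and does not depend on $t$. By the fundamental lemma and Lemmas \ref{atell} and \ref{atinfinity}, the right side of \eqref{tf} is
\[ c(\varrho)\sum_{\phi'}\Big(\prod_{v\in\Sigma_\infty}\varrho_v(s(\phi'_v))\Big)\sum_wM_{H^\flat}(\phi';w(t)),\qquad c(\varrho)\neq0 . \]
The sum is over a finite set of good parameters $\phi'$ for $H^\flat$, which contains $\phi$ and does not depend on $\varrho$.

Let $m(\phi')$ be the coefficient of $\theta$ in $\sum_wM_{H^\flat}(\phi';w(t))$. Then $m(\phi')\geq0$, and $m(\phi)>0$ by Proposition \ref{inner}. The function
\[ \varrho\mapsto\sum_{\phi'}m(\phi')\prod_v\varrho_v(s(\phi_v')) \]
is thus the Fourier transform of a nonzero positive measure on $(\wh T[2]/Z(\wh H))^{\Sigma_\infty}$. It is nonzero at some $\varrho$. For that $\varrho$, the character $\theta$ appears on the left side of \eqref{tf}, so $(\phi,\theta)$ occurs in $H_\varrho$.
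\end{proof}

\begin{coro}\label{compact}
If $[E:\Q]$ is even, then $G$ has a form $\GG$ which is compact at infinity. Every pair $(\phi,\theta)$ which occurs in a form of $H_0$ occurs in $\GG$.
\end{coro}

\begin{proof}
The compact real form of $G$ is inner because $-1\in W$. The Kottwitz invariant of its class in $H^1(\R,G_{\rm ad})$ is killed by $2$. So the invariants at the real places add up to zero, and $\GG$ exists by \cite[Proposition 2.6]{Ko}. The second assertion follows from Propositions \ref{step} and \ref{inner}.
\end{proof}

\section{Representations of $\GL_2(\Qp)$ and Hilbert modular forms}

In this part we show that every character of nonnegative slope for $\GL_2(\Qp)$ is, up to twist, a local component of a point of a Hilbert eigenvariety.

\subsection{The local correspondence}\label{local}

We recall what we need from the $p$-adic Langlands correspondence for $\GL_2(\Qp)$. All the statements are invariant under twisting, so its normalization does not matter.

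Let $c:\Qp^\times\to L^\times$ be a continuous character with $\val\,c(p)\geq0$. We call $c$ \emph{critical} if there is an integer $h\geq0$ such that $c(x)=x^h$ near $1$ and $\val\,c(p)\geq2h+2$. In that case the character $c'=cx^{-2h-2}$ satisfies $\val\,c'(p)\geq0$ and is not critical. Moreover, if $\mu_1/\mu_2=c$, the $(h+1)$-th derivative gives a continuous equivariant surjection
\begin{equation}\label{theta}
I(\mu_1,\mu_2)\longrightarrow I(\mu_1x^{-h-1},\mu_2x^{h+1}).
\end{equation}

To a noncritical $c$ we attach a two-dimensional representation $r(c)$ of $\Gal_{\Qp}$.
\begin{itemize}
\item If $\val\,c(p)>0$, then $r(c)$ is an absolutely irreducible trianguline representation with parameters $(\delta_1,\delta_2)$ such that $\delta_1/\delta_2=c\eps$.
\item If $\val\,c(p)=0$, then $r(c)$ is a nonsplit extension with subobject $c\eps$ and quotient $1$.
\end{itemize}

Every absolutely irreducible admissible unitary Banach representation $\Pi$ of $\GL_2(\Qp)$ has a semisimple two-dimensional \emph{parameter}. It is given by the action on $\Pi$ of the pseudo-deformation ring \cite{Pa2}.

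\begin{theo}\label{gl2}
Let $\Pi$ be as above and of infinite dimension.
\begin{itemize}
\item[(i)] If $c$ is noncritical, $\val\,c(p)>0$, and the parameter of $\Pi$ is a twist of $r(c)$, then there is a nonzero map $I(\mu)\to\Pi$ with $\mu_1/\mu_2=c$.
\item[(ii)] If the parameter of $\Pi$ is reducible, then there is a nonzero map $I(\mu)\to\Pi$ with $\mu$ unitary.
\end{itemize}
\end{theo}

\begin{proof}
In case (i), $\Pi$ is the representation attached to its parameter \cite{Pa2}. The assertion is then due to \cite{BB,Co1,Pa1}; see \cite{Co2} for a uniform statement. In case (ii), $\Pi$ is a subquotient of a continuous unitary principal series \cite{Pa2}. Being of infinite dimension, it is a quotient of it.
\end{proof}

\subsection{Residual representations}\label{residual}

Our next task is to make a finite collection of local residual representations global and modular over a single field.

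Let $c_1,\dots,c_n$ be characters with $\val\,c_i(p)\geq0$. Let $r_i$ be an $\OO$-lattice in $r(c_i)$, or in $r(c_i')$ if $c_i$ is critical, and let $\bar r_i$ be its reduction. We also fix a sum $\bar r_0$ of a nontrivial unramified character and $\bar\eps^{-1}$.

Let $e\neq p$ be an odd prime, and let $b_1,\dots,b_n$ be integers prime to $e$. Let $\ell$ be a prime with $\ell\equiv1\bmod p$ and $\ell\equiv-1\bmod e$. Choose a character $\vartheta$ of order $e$ of the inertia group of $\Q_\ell$. Define $\phi_i:\Gal_{\Q_\ell}\to\SL_2(\OO)$ by letting inertia act through $\mathrm{diag}(\vartheta^{b_i},\vartheta^{-b_i})$, and a fixed Frobenius through $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The reduction $\bar\phi_i$ is absolutely irreducible. We take $L$ large enough that $|k|>5$.

\begin{lemm}\label{globalize}
There exist a totally real field $E$ of even degree in which $p$ and $\ell$ split completely, a partition $\Sigma_p=\Sigma_1\sqcup\Sigma_2$ with $|\Sigma_2|=5|\Sigma_1|$, and modular representations $\bar\rho_i:\Gal_E\to\GL_2(k)$ for $1\leq i\leq n$, such that:
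\begin{itemize}
\item[(i)] $\bar\rho_i(\Gal_{E(\zeta_p)})=\GL_2(k)$, and $\bar\rho_i$ is unramified outside $p\ell$;
\item[(ii)] the restriction of $\bar\rho_i$ at $v$ is $\bar r_i$ for $v\in\Sigma_1$, is $\bar r_0$ for $v\in\Sigma_2$, and is $\bar\phi_i$ for $v\in\Sigma_\ell$.
\end{itemize}
\end{lemm}

\begin{proof}
We follow \cite[\S3]{Cal}. Start from a totally real sextic field in which $p$ and $\ell$ split completely. Put one of its places above $p$ in $\Sigma_1$ and the other five in $\Sigma_2$. In all the extensions below, the places above $p\ell\infty$ split completely, and $\Sigma_1$, $\Sigma_2$ are replaced by their preimages.

Apply \cite[Proposition 3.2]{Cal} to the finite group $\GL_2(k)^n$. Over a finite extension, it gives totally odd representations $\bar\rho_i$ which have the local restrictions (ii) and remain surjective after adjoining $\zeta_p$. Each further extension is taken linearly disjoint from the field cut out by the $\bar\rho_i$ and $\bar\eps$. A solvable extension removes the ramification outside $p\ell$.

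Finally, by \cite[Theorem 5.1.1 and \S8.2]{Sn}, a totally odd residual representation becomes modular over a totally real extension in which a given finite set of places splits completely, and which is linearly disjoint from a given field. It stays modular over every further totally real extension linearly disjoint from a certain finite extension. We can therefore treat $\bar\rho_1,\dots,\bar\rho_n$ in turn.
\end{proof}

Let $\psi_i$ be the Teichm\"uller lift of $\bar\eps\det\bar\rho_i$. It is totally even, unramified outside $\Sigma_1$, and trivial at the places of $\Sigma_\ell$. As $p$ is odd, we may twist $r_i$ by a character with trivial reduction so that $\det r_i=\psi_{i,v}\eps^{-1}$ for $v\in\Sigma_1$.

\subsection{Lifts with a prescribed local component}

Here the places of $\Sigma_2$ are used to lift $\bar\rho_i$ while keeping exact control at $\Sigma_1$. We fix $i$ and drop it from the notation. All deformations have determinant $\psi\eps^{-1}$, and $\ad$ denotes the trace zero adjoint representation of $\bar\rho$.

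A \emph{Ramakrishna place} is a place $v\nmid p\ell$ of norm $q_v\not\equiv\pm1\bmod p$ such that the eigenvalues of $\bar\rho(\mathrm{Frob}_v)$ have ratio $q_v$. At such a place the deformation space is the union of two formally smooth components. One is the unramified component. The other, the Steinberg component, parametrizes the unramified twists of extensions of $1$ by $\eps$.

\begin{prop}\label{lift}
There is a finite set $Q$ of Ramakrishna places with the following property. Let $R$ be the universal ring for the deformations of $\bar\rho$ which are unramified outside $\Sigma_p\cup\Sigma_\ell\cup Q$ and lie on the Steinberg component at $Q$. Then:
\begin{itemize}
\item[(i)] $R$ has an $\OO$-point $\rho$ which is isomorphic to $r$ at each place of $\Sigma_1$ and is reducible at each place of $\Sigma_2$;
\item[(ii)] $R$ is a domain of dimension $1+2[E:\Q]$.
\end{itemize}
\end{prop}

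\begin{proof}
Write $h^0_v=\dim H^0(E_v,\ad)$. We define subspaces $\mathcal L_v\subset H^1(E_v,\ad)$ as follows.
\begin{itemize}
\item For $v\in\Sigma_1$ we take $\mathcal L_v=0$.
\item For $v\in\Sigma_2$ we take the tangent space of the upper triangular deformations. The ratio of the two characters of $\bar r_0$ is different from $1$ and $\bar\eps^{\pm1}$. So these deformations are unobstructed, $H^2(E_v,\ad)=0$, and $\dim\mathcal L_v=h_v^0+2$.
\item For $v\in\Sigma_\ell$, all the groups $H^j(E_v,\ad)$ vanish, because $\bar\phi$ is absolutely irreducible and $\ell\equiv1\bmod p$.
\end{itemize}
Each real place has $h^0_v=1$. The Greenberg--Wiles formula for the Selmer group and the dual Selmer group gives
\begin{equation}\label{gw}
\dim H^1_{\mathcal L}-\dim H^1_{\mathcal L^\perp}=-\sum_{v\in\Sigma_1}h_v^0+2|\Sigma_2|-[E:\Q]\geq|\Sigma_2|-4|\Sigma_1|>0 .
\end{equation}

We can now apply Ramakrishna's argument (\cite{Ra}, \cite[Lemma 1.2]{Ta}). The image of $(\bar\rho,\bar\eps)$ is $\GL_2(k)\times\mathbf F_p^\times$. For this group, $\ad$ and $\ad(1)$ are irreducible over $\mathbf F_p$, are not isomorphic, and have trivial $H^1$. Suppose that $H^1_{\mathcal L^\perp}\neq0$. By \eqref{gw}, both Selmer groups then contain a nonzero class. By Chebotarev's theorem there is a Ramakrishna place at which both classes have nonzero restriction. Adding this place, with the tangent space of the Steinberg component as local condition, lowers both dimensions by one. After finitely many steps we obtain a set $Q$ with $H^1_{\mathcal L^\perp}=0$.

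By Poitou--Tate duality, the global $H^2$ now injects into the sum of the local ones, and the global $H^1$ surjects onto $\bigoplus_vH^1(E_v,\ad)/\mathcal L_v$. Consider a deformation over an artinian ring which satisfies the conditions at $\Sigma_2$ and $Q$. It follows that it lifts along any small extension, still satisfying these conditions, with arbitrarily prescribed lifts at the places of $\Sigma_1$. Lifting successively along the quotients of $\OO$, with the reductions of $r$ at $\Sigma_1$, gives (i).

The same argument applies when we drop the condition at $\Sigma_2$, since the dual Selmer group can only decrease. Add framings at $\Sigma_1$, which adjoins $4|\Sigma_1|-1$ variables to $R$. The resulting ring is formally smooth over the completed tensor product of the local lifting rings at $\Sigma_1$. Its relative dimension is
\[ \dim H^1_{\mathcal L}+\sum_{v\in\Sigma_1}(h^0_v+1)-1=3|\Sigma_2|-[E:\Q]+|\Sigma_1|-1 , \]
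where $\mathcal L$ now has no condition at $\Sigma_2$. Each local lifting ring is an $\OO$-flat domain of relative dimension $6$, and remains so after enlarging $\OO$ \cite{BIP}. Hence $R$ is a domain. Its relative dimension is $3|\Sigma_1|+3|\Sigma_2|-[E:\Q]=2[E:\Q]$.
\end{proof}

\subsection{Points of the Hilbert eigenvariety}

It remains to find the lift $\rho$ in a space of $p$-adic automorphic forms.

Let $D$ be the quaternion algebra over $E$ ramified exactly at $\Sigma_\infty$. Let $U^p$ be an Iwahori subgroup at $Q$, the first principal congruence subgroup at $\Sigma_\ell$, and maximal elsewhere. We use the central character $\psi$. Let $\fm$ be the maximal ideal attached to $\bar\rho$, and let $\mathbf T_\fm$ be the big Hecke algebra of $\cB(U^p)_\fm$. It is a quotient of the ring of deformations of $\bar\rho$ unramified outside $\Sigma_p\cup\Sigma_\ell\cup Q$.

\begin{theo}[Pan]\label{pan}
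\begin{itemize}
\item[(i)] Every irreducible component of $\mathrm{Spec}\,\mathbf T_\fm$ has dimension at least $1+2[E:\Q]$.
\item[(ii)] Let $\rho$ be an $\OO$-point of $\mathbf T_\fm$. After enlarging $L$, the corresponding eigenspace of $\cB(U^p)_\fm$ contains a representation $\wh\bigotimes_{v\in\Sigma_p}\Pi_v$. Here $\Pi_v$ is absolutely irreducible, admissible and unitary, and its parameter is a twist of the semisimplification of $\rho|_{\Gal_{E_v}}$.
\end{itemize}
\end{theo}

\begin{proof}
Part (i) is \cite[Theorem 3.6.1]{Pan}. For (ii), let $P=\wh\bigotimes_vP_v$ be the projective generator of the relevant block. Let $M$ be the module of homomorphisms from $P$ to the dual of the unit ball of $\cB(U^p)_\fm$. By \cite[Theorem 3.5.5]{Pan} and its corollaries, $M$ is a faithful finitely generated $\mathbf T_\fm$-module, and the local pseudo-deformation rings act on it through the Galois representation over $\mathbf T_\fm$. So the fibre of $M[1/p]$ at $\rho$ is nonzero and of finite dimension. An absolutely irreducible quotient of it under $\bigotimes_v\mathrm{End}(P_v)$ is a tensor product. Tensoring with $P$ and dualizing, we embed in the eigenspace a completed tensor product of nonzero admissible representations. We take an absolutely irreducible subrepresentation of each factor.
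\end{proof}

We now restore the index $i$, and write $\cS_i=\cS(U_i^p)_{\fm_i}$.

\begin{theo}\label{hilbert}
For each $i$ there is a point $\mu_i=(\mu_{i,1},\mu_{i,2})\in\cS_i$ such that $\mu_{i,1}/\mu_{i,2}=c_i$ at every place of $\Sigma_1$.

Moreover, let $\pi$ be an automorphic representation which contributes to $\cB(U_i^p)_{\fm_i}$. Then $\pi$ transfers to a cuspidal representation of $\GL_2(\A)$. It has parameter $\phi_i$ at $\Sigma_\ell$, has Iwahori-fixed vectors at $Q_i$, and is unramified at the other finite places prime to $p$.
\end{theo}

\begin{proof}
We drop $i$ again. The transfer of $\pi$ is cuspidal because $\bar\rho$ is irreducible. At $v\in\Sigma_\ell$, the only deformation of $\bar\phi$ with our determinant is an unramified twist of $\phi$. The central character of $\pi_v$ is trivial, and $\phi$ is isomorphic to its unramified quadratic twist. So $\pi_v$ has parameter $\phi$. The other assertions about $\pi$ follow from the choice of $U^p$.

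By \cite[Corollary 3.1.7]{Ge}, $\bar\rho$ has a modular lift of weight two and determinant $\psi\eps^{-1}$ which is unramified outside $\Sigma_p\cup\Sigma_\ell\cup Q$ and is an unramified twist of Steinberg at every place of $Q$. This lift is a point of $\mathrm{Spec}\,\mathbf T_\fm$. An irreducible component through it cannot be unramified at any place of $Q$, so it is contained in $\mathrm{Spec}\,R$. By Theorem \ref{pan}(i) and Proposition \ref{lift}(ii), it equals $\mathrm{Spec}\,R$. Hence the lift $\rho$ of Proposition \ref{lift}(i) is a point of $\mathbf T_\fm$.

Take the $\Pi_v$ given by Theorem \ref{pan}(ii). None of them is a character: by strong approximation, functions invariant under $\SL_2(E_v)$ factor through the reduced norm, whereas $\bar\rho$ is irreducible. By Theorem \ref{gl2}, each $\Pi_v$ receives a nonzero map from some $I(\mu_v)$. These characters define a point $\mu\in\cS(U^p)_\fm$.

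Suppose that $c$ is noncritical. If $\val\,c(p)>0$, Theorem \ref{gl2}(i) gives $\mu_1/\mu_2=c$ at $\Sigma_1$. If $\val\,c(p)=0$, all the $\mu_v$ are unitary, and we have a nearly ordinary eigenform. By \cite{Hi}, $\rho|_{\Gal_{E_v}}$ then has a subobject $\delta_1$ and a quotient $\delta_2$ with $\delta_1/\delta_2=\eps\mu_{1,v}/\mu_{2,v}$. Since $r(c)$ is nonsplit, it has only one stable line. So again $\mu_1/\mu_2=c$ at $\Sigma_1$.

If $c$ is critical, this argument gives a point with ratio $c'$. We then compose with \eqref{theta} at the places of $\Sigma_1$.
\end{proof}

\section{Unitary principal series of $G(\Qp)$}

We now put the two preceding parts together.

\subsection{Interpolation of the transfer}

In this paragraph $G$ is semisimple with $-1\in W$. We prove the following global statement.

\begin{theo}\label{global}
Let $\chi$ be a continuous character of $T(\Qp)$ whose slope lies in the cone of a frame. There exist a totally real field $E$ in which $p$ splits completely, a form $\GG$ of $G$ over $E$ which is compact at infinity, a level $U^p$, and a point of $\cS(U^p)$ whose component at some place above $p$ is $\chi$.
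\end{theo}

We use the notation of \S\ref{transfer} for the given frame. Put $\chi'=\chi\cdot(\eps\circ\kappa)$ and $c_i=\chi'\circ\beta_i^\vee$. Since $\eps$ is unitary, $\val\,c_i(p)=\langle\slope(\chi),\beta_i^\vee\rangle\geq0$.

For an odd prime $e$, the $\beta_i$ form a basis of $X/eX$. If $e\neq p$ is large, we can therefore choose $b_i$ prime to $e$ such that $\sum_ib_i\beta_i\in X/eX$ has trivial stabilizer in $W$. Choose $\ell$ as in \S\ref{residual}, and large enough for \S\ref{testfunctions}. Let $\phi_\ell$ be the composite of $(\phi_1,\dots,\phi_n)$ with $\SL_2^n\to\wh H_0$. It satisfies condition (ii) in the definition of a good parameter.

Lemma \ref{globalize} and Theorem \ref{hilbert} provide $E$, characters $\psi_i$, and points $\mu_i\in\cS_i$. Fix $v_0\in\Sigma_1$.

\begin{lemm}\label{omega}
There is a character $\omega$ of finite order of $T(\A)/T(E)$ such that $\omega\circ\beta_i^\vee=\psi_i^{-1}$ for all $i$, $\omega_v=1$ for $v\in\Sigma_\ell$, and $\omega_{v_0}\prod_i\mu_{i,1,v_0}\circ\beta_i=\chi'$.
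\end{lemm}

\begin{proof}
Consider the isogeny $\prod_i\beta_i^\vee:\Gm^n\to T$, and let $Z$ be its kernel. By Lemma \ref{chain}(i), in suitable coordinates it is a product of identity maps and squaring maps. An element of $E$ which is everywhere locally a square is a square. So the induced map on id\`ele classes has closed image, and its kernel is the image of $Z(\A)$.

Thus $(\psi_i^{-1})_i$ comes from a character $\omega$ as soon as it is trivial on each $Z(E_v)\subset\{\pm1\}^n$. For $v\notin\Sigma_1$ we have $\psi_{i,v}(-1)=1$. For $v\in\Sigma_1$ we have $\psi_{i,v}=\mu_{i,1,v}\mu_{i,2,v}$, so $\psi_{i,v}(-1)=c_i(-1)=\chi'(\beta_i^\vee(-1))$. In both cases the condition holds. The character $\omega$ has finite order because $\omega^2$ is determined by the $\psi_i$.

The two remaining identities hold after composition with each $\beta_i^\vee$. So they hold up to local characters which are trivial on the image of $(E_v^\times)^n$. In the above coordinates, these are tuples of quadratic characters. Finitely many local quadratic characters are the components of a global one, and we modify $\omega$ accordingly.
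\end{proof}

Let $\GG$ be as in Corollary \ref{compact}, and let $\cT$ be its space of characters at $p$. We define an analytic map $j:\prod_i\cS_i\to\cT$ by
\[ j(\nu_1,\dots,\nu_n)=\omega_p\cdot(\eps\circ\kappa)^{-1}\prod_i\nu_{i,1}\circ\beta_i . \]
By Lemma \ref{omega}, the component of $j(\mu_1,\dots,\mu_n)$ at $v_0$ is $\chi$.

Call a weight $a=(a_{i,v})\in(\Z^{\Sigma_p})^n$ \emph{good} if, for each $v$, the element $\lambda_v=\sum_i(a_{i,v}+\frac12)\beta_i$ satisfies $\langle\lambda_v,\alpha^\vee\rangle\geq2$ for all positive roots $\alpha$ of $G$.

\begin{lemm}\label{classicaltransfer}
There is a level $U^p$ for $\GG$ such that $j(\nu)\in\cS(U^p)$ for every classical point $\nu\in\prod_i\cS_i$ of good weight.
\end{lemm}

\begin{proof}
Fix a large set $S$ which contains the $Q_i$ and the places where $\omega$ is ramified. Let $\nu$ be attached to pairs $(\pi_i,\theta_i)$, and view the $\pi_i$ as cuspidal representations of $\GL_2(\A)$. Extend $\theta_i$ to an exponent of $\pi_{i,S}$. It is unramified outside $\Sigma_p$.

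Let $\widetilde H=\SL_2^n\rtimes T$, where $t\in T$ acts on the $i$-th factor by conjugation by $d_i(t)=\mathrm{diag}(\beta_i(t),1)$. The natural map $\widetilde H\to H_0$ is onto, and its kernel is a central torus $\Gm^n$. Consider the homomorphism
\[ \widetilde H\to\GL_2^n\times T,\qquad(g,t)\mapsto((g_id_i(t))_i,t). \]
It sends an element $(z_i)$ of that kernel to $((z_i)_i,\prod_i\beta_i^\vee(z_i))$. By the choice of $\omega$, the cusp forms in $\pi_1\otimes\dots\otimes\pi_n\otimes\omega$ therefore restrict to cusp forms on $H_0(\A)$. The restrictions are not all zero. Let $\pi_0$ be an irreducible constituent of the space they span.

Each $\pi_{0,v}$ is a constituent of the local restriction. At a finite place, these constituents are conjugate under the diagonal torus of $\GL_2^n$, so they all have the same exponents. This gives the following description of $\pi_0$.
\begin{itemize}
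\item At $S$, it has the exponent $\theta=\omega_S\prod_i\theta_{i,1}\circ\beta_i$.
\item At a real place $v$, it is a discrete series with infinitesimal character $\lambda_v$.
\item At $v\in\Sigma_\ell$, it is a constituent of the pullback of $\bigotimes_i\pi_{i,v}$ along $H_0\to\mathrm{PGL}_2^n$. By Mackey theory it is compactly induced from a Deligne--Lusztig representation, attached to the torus of type $-1$ and to the character given by $\phi_\ell$ on inertia. So it lies in the packet of $\phi_\ell$.
\item At every other place, it has a vector fixed by a hyperspecial subgroup.
\end{itemize}

Thus $(\phi,\theta)$ occurs in a form of $H_0$, for the good parameter $\phi$ given by the $\lambda_v$ and by $\phi_\ell$. By Corollary \ref{compact} it occurs in $\GG$, in some representation $\pi$. At $S\setminus\Sigma_p$, the character $\theta$ is an unramified twist of $\omega$. At $\Sigma_\ell$, the packet is fixed. So $\pi$ has vectors fixed by a subgroup $U^p$ which does not depend on $\nu$.

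The representation $\pi_\infty$ is self-dual, with highest weight $\xi_v=\lambda_v-\eta_G=\sum_ia_{i,v}\beta_i-\kappa$. By \eqref{classicalgl2},
\[ \theta_v\,\xi_v\,|\eta_G|^{-1}=\omega_v\,(\kappa|\kappa|)^{-1}\prod_i\big(\theta_{i,1,v}\,x^{a_{i,v}}|x|^{-1/2}\big)\circ\beta_i=j(\nu)_v \]
for $v\in\Sigma_p$. So $j(\nu)$ is a classical point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Let $Y_i$ be a geometrically irreducible component of $\cS_i$ through $\mu_i$. The product $Y=\prod_iY_i$ is irreducible. By Proposition \ref{eigen}(ii), it contains an affinoid open subset $\Omega$ which is finite over a polydisc $V\subset\cW^n$ with integral centre. Every irreducible component of $\Omega$ surjects onto $V$.

The integral weights are Zariski dense in $V$. If $a$ is one of them and $N$ is large, the weight with components $a_{i,v}+(p-1)p^N\langle\eta_G,\beta_i^\vee\rangle$ lies in $V$. It is good, since we have added $2(p-1)p^N\eta_G$ to each $\lambda_v$. These weights tend to $a$ in $V$, and their components tend to $+\infty$. By Proposition \ref{eigen}(iii), the classical points of good weight are therefore Zariski dense in $\Omega$, and hence in $Y$.

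By Lemma \ref{classicaltransfer} they lie in the closed analytic set $j^{-1}(\cS(U^p))$. So this set contains $Y$, and in particular $j(\mu_1,\dots,\mu_n)\in\cS(U^p)$.
\end{proof}

\subsection{Nonvanishing and admissibility}\label{final}

We finish with the local consequences. Now $G$ is any split connected reductive group over $\Qp$ such that the Weyl group of $G^{\rm der}$ contains $-1$. Frames are those of $G^{\rm der}$, and their cones lie in the span of the roots.

\begin{theo}\label{main}
If $\slope(\chi)$ lies in the cone of a frame, then there is a nonzero continuous $G(\Qp)$-equivariant map $\Phi$ from $I(\chi)$ to an admissible unitary Banach representation of $G(\Qp)$.
\end{theo}

\begin{proof}
For semisimple $G$, this follows from Theorem \ref{global} and Lemma \ref{oneplace}. If $L$ was enlarged, we restrict scalars at the end.

In general, the restriction of $I(\chi)$ to $G^{\rm der}(\Qp)$ is a principal series to which the semisimple case applies. Let $\Pi$ be the closure of its image. The hypothesis implies that $\chi$ is unitary on the centre $Z_G(\Qp)$. So $\Pi$ extends to a unitary representation of the open subgroup of finite index $Z_G(\Qp)G^{\rm der}(\Qp)$, with the centre acting through $\chi$. We induce it to $G(\Qp)$ and apply Frobenius reciprocity.
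\end{proof}

Every such cone contains the dominant chamber, so this proves the theorem of the introduction. For $G=\mathrm{SO}_{2n+1}$, for example, the short positive roots form a frame, and Theorem \ref{main} applies as soon as the $n$ coordinates of the slope are nonnegative.

\begin{coro}\label{generic}
Let $\chi$ be as in Theorem \ref{main}, with derivative $d\chi$. Suppose that $\langle d\chi+\eta_G,\alpha^\vee\rangle$ is not a positive integer for any positive root $\alpha$. Then $I(\chi)$ has a continuous invariant norm whose completion is admissible.
\end{coro}

\begin{proof}
The associated Verma module is simple, so $I(\chi)$ is topologically irreducible \cite{OS}. Hence $\Phi$ is injective.
\end{proof}

Suppose now that $\chi$ is the product of a dominant algebraic character $\xi$ and a smooth character. Then $I(\chi)$ contains a locally algebraic principal series $\pi(\chi)$. It is the tensor product of a smooth principal series with the algebraic representation of highest weight $\xi$.

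\begin{coro}\label{bs}
Suppose that $\slope(\chi)$ lies in the cone of a frame. Suppose also that, for each simple root $\alpha$, the coefficient of $\alpha$ in $\slope(\chi)$ is less than $\langle\xi,\alpha^\vee\rangle+1$. Then $\pi(\chi)$ has a nonzero equivariant map to an admissible unitary Banach representation. If $\pi(\chi)$ is irreducible, it has an invariant norm.
\end{coro}

\begin{proof}
We show that $\Phi$ does not vanish on $\pi(\chi)$, by the usual small slope argument. Put $k_\alpha=\langle\xi,\alpha^\vee\rangle+1$. Let $\Theta_\alpha$ be the $k_\alpha$-th power of the right invariant vector field on $N$ attached to $\alpha$. For a set $\Lambda$ of simple roots, let $A_\Lambda\subset A$ be the common kernel of the $\Theta_\alpha$ for $\alpha\in\Lambda$. It is stable under the maps $f\mapsto f_u$ and under projection to weight spaces. When $\Lambda$ is the set of all simple roots, $A_\Lambda$ is the algebraic representation, so it lies in $\pi(\chi)$.

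It is thus enough to show that if $\Phi$ vanishes on $A_{\Lambda\cup\{\alpha\}}$, then it vanishes on $A_\Lambda$. Take $t=y(p)$, where $\langle\alpha,y\rangle>0$ and $y$ is orthogonal to the other simple roots. Let $f\in A_\Lambda$. Split $f_u$ according to whether or not the coefficient of $\alpha$ in the weight of a monomial is less than $k_\alpha$. The first part is killed by $\Theta_\alpha$, so it lies in $A_{\Lambda\cup\{\alpha\}}$. The second part has norm at most $|\alpha(t)|^{k_\alpha}\|f\|$. By \eqref{selfsim},
\[ \|\Phi|_{A_\Lambda}\|\leq|\chi(t)^{-1}\alpha(t)^{k_\alpha}|\cdot\|\Phi|_{A_\Lambda}\| . \]
The factor on the right is less than $1$ by hypothesis, so $\Phi$ vanishes on $A_\Lambda$.
\end{proof}

Our method only produces parameters which factor through a subgroup of type $A_1^n$, and this is the origin of the cones. The locally analytic counterpart of the Breuil--Schneider conjecture, which is not proved here, would remove them.

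\begin{conj}
The conclusion of Theorem \ref{main} holds for every split group $G$ and every $\chi$ whose slope is a nonnegative combination of positive roots.
\end{conj}

\end{document}
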